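# An Exact Structure Theorem and Polynomial Omnivores for Minor-Closed Classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Graph Minors Structure Theorem describes a minor-closed class only roughly, since its construction also produces graphs outside the class. We prove an exact version. A *scheme* is a graph with surfaces attached along their boundaries, and a *filling* of it is obtained by drawing arbitrary graphs in these surfaces. Every proper minor-closed class consists precisely of the minors of the fillings of a set of schemes that have bounded width and are recognized by a finite tree automaton. We deduce that every minor-closed class with the joint embedding property has a polynomial *omnivore*: for each $n$, one can construct in polynomial time a member of the class that contains all its $n$-vertex members as minors. This applies in particular to $K_t$-minor-free graphs. The degree of the polynomial cannot be bounded independently of the class.

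## 1 Introduction

A structure theorem for a minor-closed class says how its graphs are built. The most satisfactory ones are exact. Wagner [20] showed that the $K_5$-minor-free graphs are precisely those obtained from planar graphs and one graph on eight vertices by clique-sums of order at most three and taking subgraphs. The Graph Minors Structure Theorem (GMST) of Robertson and Seymour [13, XVI] covers every proper minor-closed class, but it is *rough* in the sense of [4]: its construction yields the class together with many other graphs.

A second way to describe a class is to exhibit graphs that generate it. Write $H\le G$ if $H$ is a minor of $G$. A non-empty minor-closed class is an *ideal* if any two of its members are minors of a third. By the Graph Minor Theorem [13, XX], every minor-closed class is a finite union of ideals. An *omnivore* of an ideal is a sequence $U_1\le U_2\le\cdots$ of its members such that every member is a minor of some $U_n$. Universal obstructions of graph parameters are made of omnivores [11].

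Every ideal has an omnivore, by repeated joint embedding, but this argument says nothing about its size. Efficient omnivores are known where an exact description is available. Every planar graph on $n$ vertices is a minor of the $(2n\times 2n)$-grid [15]. Gavoille and Hilaire [8] extended this to surfaces. Building on their result, Thilikos and Wiederrecht [17, 18] showed that Dyck-grids are polynomial omnivores for surfaces, and that they obstruct the surface versions of treewidth. This leads to the following question.

> *Does every minor-closed class have a finite exact description? Does every ideal have an omnivore that captures it, up to a polynomial, as efficiently as grids capture planar graphs?*

### 1.1 Our contribution

We answer both parts affirmatively. Graphs are finite, and loops and parallel edges are disregarded in statements about minors and classes.

**Schemes.** A *scheme* $D$ has a finite set $V(D)$ of *vertices* and a finite set $E(D)$ of *elements*. An element is an edge or a *sheet*. A sheet is a compact connected surface with non-empty boundary, together with finitely many boundary points called *ports*. Its boundary circles are its *holes*, and each hole has at least one port. Every port is attached to a vertex, and several ports may share a vertex. A hole is *large* if it has more than three ports, and *small* otherwise.

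A *filling* of $D$ is a graph obtained as follows. In each sheet we draw, without crossings, any graph that has the ports among its vertices. We then identify each port with its vertex and keep the edges of $D$.

We picture a sheet in *standard form*. Its holes lie in a horizontal row inside one disc of a closed surface, and all ports lie on the upper sides of the holes. This orders the ports from left to right, and the order is part of the sheet. Any order of the holes can be realized in this way.

Let $I(D)$ be the incidence graph of vertices and elements. A sheet $\Delta$ has *depth* at most $w$ if, for every $i$, some set of at most $w$ vertices of $D$ separates in $I(D)-\Delta$ the vertices of the first $i$ ports from those of the other ports. The scheme has *width* at most $w$ if

1. $I(D)$ has treewidth at most $w$, and
2. every sheet has Euler genus at most $w$, depth at most $w$, and at most $w$ large holes.

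For example, a single sheet with one port generates the graphs embeddable in a given surface. A sphere with many one-port holes, whose vertices have a common neighbour, generates apex graphs. The planar pieces in Wagner's theorem are spheres with small holes.

Schemes of bounded width can be written as terms over a finite signature, as we explain in Section 3. A set of terms is *regular* if a finite tree automaton recognizes it.

**Theorem 1.1.** *For every proper minor-closed class $\mathcal C$ there is a regular set $\mathfrak L$ of terms, describing schemes of bounded width, such that a graph belongs to $\mathcal C$ if and only if it is a minor of a filling of a scheme described by $\mathfrak L$.*

Thus the surfaces of the GMST can be chosen so that what is drawn on them does not affect membership. All remaining constraints of the class are checked by a finite automaton.

**Omnivores.** The description has the following quantitative consequence.

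**Theorem 1.2.** *Every ideal $\mathcal C$ has an omnivore $\langle U_n\rangle$ such that $U_n$ contains every graph of $\mathcal C$ on at most $n$ vertices as a minor, and $U_n$ can be constructed in time $n^{O(1)}$.*

In particular, any two members of an ideal are minors of a member of polynomial size. Every class closed under disjoint unions has the joint embedding property, so we obtain the following.

**Corollary 1.3.** *For every $t\ge2$ and $n$, there is a $K_t$-minor-free graph on $n^{O_t(1)}$ vertices that contains every $n$-vertex $K_t$-minor-free graph as a minor.*

A *finite universal obstruction* of a minor-monotone parameter is a finite set of minor-increasing sequences of graphs such that the parameter is bounded on a minor-closed class exactly when the class misses a graph from each sequence [11]. This property depends only on the ideals that the sequences generate. Hence Theorem 1.2 gives the following.

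**Corollary 1.4.** *If a parameter has a finite universal obstruction, then it has one whose sequences are constructible in polynomial time, and in which every $n$-vertex minor of a graph of a sequence is a minor of its $n$-th graph.*

The exponent must depend on the class.

**Theorem 1.5.** *For every $c$ there is an ideal of outerplanar graphs in which any member that contains all members on at most $n$ vertices as minors has $\Omega(n^c)$ vertices.*

### 1.2 Earlier work

Finite structural descriptions were obtained for ideals of trees by Robertson, Seymour, and Thomas [14]. For classes of bounded treewidth, Theorem 1.1 needs no sheets and follows from Courcelle's theory of graph grammars [5]. Minor-universal trees were studied by Bodini [3]. The subgraph analogue of Corollary 1.3 is false: a $K_t$-minor-free graph that contains all $n$-vertex planar graphs as subgraphs has exponential size [1].

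The closest structural result is the local structure theorem with finite index of Paul, Protopapas, Thilikos, and Wiederrecht [12]. It arranges that each type of cell is either abundant or confined to vortices. We use this idea, which goes back to [13, XIII and XIX]. Our additional task is to show that the remaining surfaces can all be refilled arbitrarily without leaving the class.

We borrow several other ideas. Linked decompositions and their connection with Friedman's gap condition come from [19] and [13, IV], and linked vortices from [13, XVII]. We uncross well-linked sets in the manner of Korhonen [9]. Replacing a piece by a smallest piece of the same type is standard in kernelization [2].

### 1.3 Overview of the proof and the structure of the paper

In Section 2 we turn suitable regions of the surfaces of the GMST into sheets. In Section 3 we encode schemes by terms so that a well-quasi-order on terms implies minor containment. In Section 4 we construct small universal terms and fillings. Section 5 proves the lower bound, and Section 6 assembles the main theorems.

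Except in Sections 3 and 5, $\mathcal C$ is a fixed proper minor-closed class and $K_t\notin\mathcal C$. A scheme is *sound* if all its fillings belong to $\mathcal C$. A quantity is *bounded* if it is at most a constant that depends only on $\mathcal C$. The *principal vertices* of a subdivision of $H$ are those corresponding to $V(H)$.

## 2 Freeing the surfaces

In this section we prove the structural half of Theorem 1.1.

**Theorem 2.1.** *Every graph in $\mathcal C$ is a minor of a filling of a sound scheme of bounded width.*

### 2.1 Layers

We use the following form of the GMST.

**Proposition 2.2** ([6, Theorem 4]). *There is a constant $a$ such that every $K_t$-minor-free graph has a rooted tree decomposition with the following property. Each bag $\beta$ has a set $A$ of at most $a$ vertices that includes its intersection with the parent bag. The torso of $\beta$ minus $A$ is a subgraph of a graph $G_0\cup G_1\cup\dots\cup G_q$ with $q\le a$, where:*

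1. *$G_0$ is embedded in a closed surface of Euler genus at most $a$.*
2. *The vortices $G_1,\dots,G_q$ are disjoint. Each meets $G_0$ in vertices $v_1,\dots,v_m$ that lie in this order on the boundary of a disc. The interiors of these discs avoid $G_0$ and each other. Each vortex has a path decomposition $B_1,\dots,B_m$ with $v_j\in B_j$ and $|B_j|\le a$.*
3. *For each child bag $\beta'$, the set $(\beta\cap\beta')\setminus A$ lies in a vortex bag $B_j$, or in a vertex, an edge, or a facial triangle of $G_0$.*

We allow the graphs $G_i$ to have dummy vertices outside the bag, so the statement survives shrinking the bags. Working from the root, replace each subtree by one restricted copy for each component of the graph strictly below it. We may thus assume that the graph strictly below each adhesion set is connected and adjacent to all of that set. After increasing $a$ and moving short vortices into $A$, we may also assume that $m\ge4$ for every vortex.

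Consider now a scheme $D$ and a tree decomposition of $I(D)$ whose adhesion sets lie in $V(D)$. The *branches* at a bag $\beta$ are the edges in $\beta$ and the parts of $D$ beyond the neighbouring bags. Their *attachments* are the ends of the edge and the adhesion set, respectively.

A *layer* at $\beta$ consists of a set $A\subseteq\beta$ of at most $a$ *apices*, at most $a$ vortices with path decompositions as above, and a graph $\Gamma$ embedded in a closed surface of Euler genus at most $a$. We require the following.

- The vertices of $\Gamma$ are *nodes* and *cells*. A cell has one, two, or three neighbours, all of them nodes.
- The edges between nodes form disjoint wheels, one with rim $v_1,\dots,v_m$ for each vortex. Every vertex of $\beta\setminus A$ is a node or lies in a vortex. Dummy nodes occur only in wheels.
- Every branch with an attachment outside $A$ is assigned to a vertex of $\Gamma$. This is either a cell whose neighbours are its attachments outside $A$, or a rim node $v_j$ such that $B_j$ contains them.
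- All but at most $a$ cells are full, in the following sense.

The *content* of a cell is the union of its branches. A cell with two nodes is *full* if some filling of its content has a path between them that avoids $A$. A cell with three nodes is *full* if some filling of its content has a connected subgraph that avoids $A$ and the nodes and is adjacent to all three nodes. Cells with one node are always full.

In the *node graph*, two nodes are adjacent if they are adjacent in $\Gamma$ or share a cell.

**Lemma 2.3.** *For every $G\in\mathcal C$, the graph $I(G)$ has a tree decomposition as above in which each bag has bounded size or carries a layer with a 3-connected node graph.*

*Proof.* Start from Proposition 2.2 and put each edge of $G$ in one bag. At a bag, draw a wheel in each vortex disc, and assign branches to rim nodes where possible. Among the other branches, create one cell for each non-empty set of attachments outside $A$. Draw it beside the corresponding vertex, on the edge, or in the triangular face. By our connectivity assumption, all these cells are full.

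Suppose that a node graph has at least four vertices and is not 3-connected. Take a minimum separator $S$, and split $\Gamma$ along $S$ into $\Gamma_1$ and $\Gamma_2$, keeping each wheel and each cell on one side. Split the bag accordingly, with adhesion set $A\cup S$.

If $S\ne\emptyset$, the new branch at $\Gamma_i$ is assigned to a new cell adjacent to $S$. When $|S|=2$, minimality gives a path between the two nodes in $\Gamma_{3-i}$, and we draw the cell on this path. The new cell is full unless $\Gamma_{3-i}$ contains a wheel or a cell that is not full. So the total number of wheels and such cells in a layer does not increase. Repeat while possible. ∎

### 2.2 Turning regions into sheets

Fix a layer of a scheme $D$ with a 3-connected node graph. Replacing faces by discs, we may assume that $\Gamma$ is cellularly embedded in a surface $\Sigma$ of Euler genus at most $a$. Add a vertex in each face and join it to all corners of the face. This gives a triangulation $T$, possibly with parallel edges, in which every vertex is a node or adjacent to one.

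For $Y\subseteq V(T)$, let $R(Y)$ be the union of the closed faces of the dual of $T$ that correspond to $Y$. It is a compact surface, and it is connected exactly when $T[Y]$ is.

Give each cell $\sigma$ a small disc around it inside $R(\{\sigma\})$. The parts of its edges in $\Gamma$ outside this disc are its *wires*. Give the content of $\sigma$ private copies of its nodes, placed where the wires meet the disc. Contracting all wires returns $D$.

Let $F\subseteq V(T)$ avoid the wheels. The scheme $D(F)$ is obtained by deleting the parts of the wires inside $R(F)$ and contracting their other parts. Each component of $R(F)$, minus the open discs of its cells, becomes a sheet. Its ports are the points where wires meet its boundary. Sheets without ports are dropped, and holes without ports are capped.

We have $D(\emptyset)=D$. If $F\subseteq F'$, then every filling of $D(F)$ is a minor of a filling of $D(F')$, because we can draw the wires in $R(F')\setminus R(F)$.

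The next lemma will control the depth of the sheets. Let $K$ be a connected proper subset of $V(T)$. A *leg* is an edge from $K$ to $N(K)$, and its *outer end* is its end in $N(K)$. The legs cross the boundary circles of $R(K)$, which order them cyclically.

An *$m$-forest for $K$* is a forest $\Phi$ in $T-K$ that contains $N(K)$, consists of at most $m$ rooted trees of height at most $m$, and has all its leaves in $N(K)$. Suppose that a set $Y$ disjoint from $K$ contains paths of length at most $m$ from all vertices of $N(K)$ to some set of at most $m$ vertices. Then breadth-first search finds an $m$-forest in $Y$.

**Lemma 2.4.** *There is a function $c(m)$ such that the following hold whenever $\Phi$ is an $m$-forest for $K$.*

1. *$R(K)$ has at most $m+a$ boundary circles.*
2. *Every component of $T-K-\Phi$ has at most $c(m)$ neighbours.*
3. *For every interval of legs on one circle, some set of at most $c(m)$ vertices of $\Phi$ separates in $T-K$ their outer ends from the outer ends of all other legs.*

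*Proof.* Let $\Sigma'=R(V(T)\setminus K)$. Each component of $\Sigma'$ contains a root, which gives (1) by the bound on the genus.

The legs divide $\partial\Sigma'$ into *gaps*. Cut $\Sigma'$ along $\Phi$ and the legs, and let $n_Q\ge1$ be the number of gaps on a resulting region $Q$. If $\Phi$ has $m'$ trees, Euler's formula gives
$$\sum_Q\big(n_Q-\chi(Q)\big)=m'-\chi(\Sigma')\le m+a .$$
Each summand is non-negative, and it is zero exactly for a disc with one gap. Call the other regions *exceptional*. Together they have at most $2(m+a)$ gaps. The vertices of $\Phi$ on the boundary of a region lie on the paths from its legs to the roots. This proves (2).

For (3), *select* the legs of the exceptional regions and the two end legs of the interval. Let $S$ be the union of their paths to the roots. A *run* is a maximal sequence of consecutive unselected legs.

Let $y\in V(\Phi)\setminus S$. All legs below $y$ are unselected. Two of them that are consecutive around the tree border a region with one gap, so they are consecutive on a circle. Hence all legs below $y$ belong to one run, and every region incident with $y$ has a leg in that run.

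Associate with a run these vertices $y$ and the vertices inside the regions at its legs. The resulting set has no further neighbours in $T-K-S$. Each run lies inside or outside the interval, so (3) follows. ∎

### 2.3 Freeing one region

We need the irrelevant vertex theorem. It is stated in [13, XXII] for disjoint paths. The form below follows by replacing each principal vertex by twins.

**Proposition 2.5.** *For every $h$ there is $r$ with the following property. Let $G$ be the union of a plane graph and a graph $G'$. Let $v$ be surrounded by $r$ disjoint cycles of the plane graph, with no vertex of $G'$ on or inside the outermost one. If $G$ contains a subdivision of a graph on at most $h$ vertices whose principal vertices lie in $G'$, then $G-v$ contains one with the same principal vertices.*

A set $S\subseteq V(T)$ is *balanced* for $W\subseteq V(T)$ if no component of $T-S$ contains more than half of $W$.

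**Lemma 2.6.** *There are constants $m$ and $\theta$ with the following property. Suppose that $D(F)$ is sound and that no set of fewer than $\theta$ vertices is balanced for $W$. Then there are a connected set $K$ avoiding the wheels and an $m$-forest $\Phi$ for $K$ such that $D(F\cup K)$ is sound, and every component of $T-K-\Phi$ contains at most half of $W$.*

*Proof.* By the Graph Minor Theorem, there is a finite set $\mathcal H$ of graphs outside $\mathcal C$ such that every graph outside $\mathcal C$ contains a subdivision of one of them. Choose $h$ large in terms of $\mathcal H$ and $a$. Take $r$ from Proposition 2.5 and put $s=4r+2$.

Let $B(x,i)$ be the ball of radius $i$ in $T$, and define $B(X,i)$ likewise for a set $X$. A *$j$-set* is a non-empty union of at most $j$ balls of radius at most $j$. We choose $m$ so that all sets $X$ for which we use the notation $K(X)$ below are $m$-sets. This is possible because the bounds in Steps 2 and 3 do not involve $m$ or $\theta$. Put $c=c(m)$.

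**Step 1: central components.** For $|S|<\theta$, let $\operatorname{big}(S)$ be the component of $T-S$ that contains more than half of $W$. Call a set *central* if it meets $\operatorname{big}(S)$ whenever $|S|\le c$.

Let $X$ be an $m$-set. Contracting the components of $T-X$ gives a graph of bounded genus and radius. Its treewidth is less than some constant $\tau$ [7]. So there are at most $\tau$ objects, each a vertex of $X$ or a component of $T-X$, whose union is balanced.

Suppose that none of these components is central. Replace each by a set of at most $c$ vertices that witnesses this. We get a set $S$ with $|S|\le\tau c$. Choosing $\theta>\tau c$, the component $\operatorname{big}(S)$ exists and avoids all the objects, a contradiction.

So $T-X$ has a central component $K$, and $X$ contains an $m$-forest $\Phi$ for it. A component $Q$ of $T-K-\Phi$ has $|N(Q)|\le c$. It differs from $\operatorname{big}(N(Q))$, which meets $K$. Hence $Q$ contains at most half of $W$ and has no central subset. In particular, the central component is unique, and we denote it by $K(X)$. Thus
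$$\text{every connected central set that avoids $X$ lies in $K(X)$.}\tag{1}$$

Define the *filled ball* $B^*(x,i)=V(T)\setminus K(B(x,i))$. Both it and its complement are connected. By (1), $B(y,j)\subseteq B^*(x,i)$ implies $B^*(y,j)\subseteq B^*(x,i)$. Also, $B^*(x,i+1)$ contains $B^*(x,i)$ and all its neighbours.

**Step 2: clean sets.** Call $X$ *clean* if, whenever $B(x,s+1)\subseteq K(X)$, we have $B^*(x,s)\subseteq K(X)$ and $R(B^*(x,s))$ is a disc. We claim that every $j$-set $X$ is contained in a clean $j'$-set, where $j'$ depends only on $j$, $a$, and $s$.

As long as some $x$ violates the condition, add $B(x,s)$. Let $K$ and $K'\subsetneq K$ be the central components before and after this step. The boundary of $R(B^*(x,s))$ lies in the interior of $R(K)$ and cuts it into pieces, one of which is $R(K')$.

A piece that is a disc must be all of $R(B^*(x,s))$ or all of its complement. The first is excluded by the choice of $x$, and in the second case the piece is $R(K')$. If no piece is a disc, all pieces have non-positive Euler characteristic. In either case $\chi(R(K'))\ge\chi(R(K))$.

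Consequently the number of boundary circles never exceeds $2-\chi(R(K(X)))\le j+2a$. Each circle is an original one or runs along a single added ball. After each step we discard the added balls that account for no circle, which does not change the central component. The process terminates, and the claim follows.

**Step 3: the choice of $K$.** Let $X_0$ be a clean set, made of boundedly many bounded balls, that contains the wheels and the cells that are not full. Given a clean set $X_i$, put
$$K_i=K(X_i),\qquad K_i^+=K(B(X_i,2s+2)).$$
If $B^*(x,s)$ meets $K_i^+$, then so does $B(x,s)$ by (1), and therefore $B(x,s+1)\subseteq K_i$. Hence
$$\text{if $B^*(x,s)$ meets $K_i^+$, then $B^*(x,s)\subseteq K_i$ and $R(B^*(x,s))$ is a disc.}\tag{2}$$

The *folio* of a cell is the set of rooted graphs on at most $h$ vertices that are topological minors of fillings of its content. The roots are its nodes and the apices. Two cells in $K_i$ are *alike* if some bijection between their nodes makes their folios equal. If $R(K_i)$ is orientable, the bijection must respect the orientation. All nodes are declared alike. The number of classes is at most a constant $q$.

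Among the classes that meet $K_i^+$, take the one used least recently, and choose a member $z_i\in K_i^+$. Choose $p_i$ so that $B^*(p_i,2r+1)$ contains $z_i$ and is inclusion-maximal with this property. Put $C_i=B^*(p_i,s)$. We claim that
$$z_i\in B^*(x,2r+1)\quad\Longrightarrow\quad x\in C_i.\tag{3}$$
If the balls of radius $2r+1$ around $x$ and $p_i$ meet, this is clear. Otherwise one of these balls lies in the other's filled ball, because the two filled balls intersect. The filled balls are then nested, and maximality gives $x\in B^*(p_i,2r+1)$.

Let $X_{i+1}$ be a clean set, obtained by Step 2, that contains $B(X_i,2s+3)\cup B(p_i,s+1)$. By (2), the sets $R(C_i)$ are pairwise disjoint discs. For $i>j$, the disc $R(C_i)$ lies in the interior of $R(K_j^+)$.

At least three nodes lie outside $C_i$, since $K(B(p_i,s+9))$ is non-empty. The node graph is 3-connected, so Menger's theorem gives the following inside $R(C_i)$.

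- If $z_i$ is a cell, then $\Gamma-z_i$ has disjoint paths from its nodes to $\partial R(C_i)$.
- If $z_i$ is a node, then $\Gamma$ has a subdivided claw with ends on $\partial R(C_i)$, centred at $z_i$ or at a cell adjacent to $z_i$.

Put $N=(2q+h+2)(qh+1)$ and $K=K_N$. By Step 1, it only remains to prove soundness.

**Step 4: moving an obstruction.** Suppose that a filling of $D(F\cup K)$ contains a subdivision $M$ of some $H_0\in\mathcal H$. We think of the vertices private to a cell as lying in its disc. Call $x\in V(T)$ *active* if $R(\{x\})$ contains a principal vertex, or if $x$ is a cell whose content has an edge of $M$ incident with a principal vertex or an apex. At most $h$ vertices are active. In an inactive cell, the edges of $M$ form at most one path, and it joins two nodes of the cell.

The orientability of $R(K_i)$ changes at most once as $i$ grows. Apart from that change, the set of classes meeting $K_i^+$ can only shrink. The sets $K_i\setminus K_i^+$ are disjoint. So there is $j$ with $j+qh<N$ such that orientability and the set of classes are constant for $j\le i\le j+qh$, and $K_j\setminus K_j^+$ has no active vertex. Each class meeting $K_j^+$ has at least $h$ members among $z_{j+1},\dots,z_{j+qh}$.

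Put $\Omega=R(K_j^+)$. Since $K\subseteq K_j^+$, we may restore the wires in $\Omega$ and regard $M$ as lying in a filling of $D(F\cup K_j^+)$. Split vertices so that $M$ has maximum degree three in $\Omega$ outside the discs of the cells, and at most one edge leaves such a disc at each point. These operations replace vertices by trees. So $M$ is now a subdivision of a graph $H_1\ge H_0$ on at most $h$ vertices.

Replace each passage through an inactive cell of $\Omega$ by a curve across its disc. What remains of $M$ in $\Omega$ is a set of disjoint curves and at most $h$ *sites*. A site is an active cell or a principal vertex outside the cells, and at most three curves end at it.

Assign distinct vertices $z_i$ with $j<i\le j+qh$ to the sites. An active cell gets a cell that is alike, and a principal vertex gets a node. Call these $z_i$ *used*. By Step 3 and equality of folios, each site can be reproduced inside its disc $R(C_i)$, with its ends on $\partial R(C_i)$.

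The surface $\Omega$ is connected. If it is orientable, our bijections can be taken to respect its orientation. So there is a homeomorphism of $\Omega$ that fixes $\partial\Omega$ and takes a small disc around each site to its disc $R(C_i)$, matching the ends. Apply it to the curves. We obtain a subdivision $M'$ of $H_1$ that consists, in $\Omega$, of the reproduced sites and of curves outside their discs.

**Step 5: removing the curves.** Construct a graph $G^*$ from $D(F)$ as follows. Fill $R(F)$ with the wires, overlaid with the part of $M'$ outside $\Omega$. For every cell of $K_j$ other than the used $z_i$, replace its content by the part of $\Gamma$ in its disc. Fill all remaining sheets as $M'$ requires.

The cells of $K_j$ are full. Hence a subdivision of $H_1$ in $G^*$ with the same principal vertices as $M'$ gives an $H_1$ minor in a filling of $D(F)$. This would contradict soundness, so it suffices to find such a subdivision.

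Add the curves of $M'$ in $\Omega$ to $G^*$, in general position and with a vertex at each crossing. The resulting graph contains $M'$, once its passages through cells of $K_j\setminus K_j^+$ are routed through $\Gamma$. Subdivide each added edge. Each subdividing vertex $v$ lies in $R(\{x\})$ for some $x\in K_j^+$ that belongs to no $C_i$ with $z_i$ used.

By (2) and (3), $B^*(x,2r+1)$ lies in $K_j$ and contains no used $z_i$. Moreover $R(B^*(x,2r))$ is a disc, being a connected subsurface of a disc with connected complement. So our graph is plane in this disc. The disc contains no principal vertex and no end of an edge that is not drawn in $\Sigma$.

For $i=0,2,\dots,2r-2$, take the union of the closed faces of $\Gamma$ that meet $R(B(x,i))$. Its frontier contains a cycle of $\Gamma$ around $R(B(x,i))$, whose vertices have distance $i+1$ or $i+2$ from $x$. These $r$ disjoint cycles surround $v$ and use no added edge.

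By Proposition 2.5 we can delete the vertices $v$ one at a time. This leaves the required subdivision in $G^*$. ∎

### 2.4 Freeing all layers

Write $T/F$ for $T$ with every component of $T[F]$ contracted.

**Lemma 2.7.** *If $D$ is sound, then there is a set $F$ such that $D(F)$ is sound and $T/F$ has bounded treewidth. Moreover, each component of $T[F]$ has an $m'$-forest in $T-F$, where $m'$ is bounded.*

*Proof.* Put $\omega=2(\theta+c(m))$. We maintain a set $F$ with $D(F)$ sound, and a collection of disjoint connected sets $P$ with $|N(P)|<\omega$ that are still to be processed. Initially $F=\emptyset$ and $P=V(T)$.

To process $P$, extend $N(P)$ by vertices of $P$ to a set $W$ of size $\omega$. If $P$ is too small for this, we are done with $P$. Otherwise there are two cases.

- Some set $S$ with $|S|<\theta$ is balanced for $W$. Put $Y=W\cup(S\cap P)$.
- No such set exists. Take $K$ and $\Phi$ from Lemma 2.6, add $(K\cap P)\setminus W$ to $F$, and put $Y=W\cup(V(\Phi)\cap P)$.

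The scheme $D(F)$ stays sound. The new sets to be processed are the components of $P-Y-F$. Each has at most $\omega/2+\max\{\theta,c(m)\}<\omega$ neighbours. The vertices of $Y$ never enter $F$.

Every vertex of $Y$ is joined inside $Y$ to a bounded set by a path of length at most $m$: follow $\Phi$ until it reaches a root or $W$. All neighbours of the new components of $T[F]$ lie in $Y$. This gives the required forests.

Finally, we show by induction that $T[P\cup N(P)]/F$ has a tree decomposition of bounded width with $N(P)$ in a bag. Contract also the new sets $P'$. The result has bounded genus and its components have bounded radius, so it has bounded treewidth [7]. In a tree decomposition of it, replace each $P'$ by $N(P')$ and add $W$ to all bags. Then attach the decompositions of the sets $P'$. ∎

*Proof of Theorem 2.1.* Take the decomposition of Lemma 2.3 and apply Lemma 2.7 to its layers one after another. Processing a layer changes its branches only by renaming their attachments. Seen from another bag, it changes only the inside of one branch, and full cells stay full. So the other layers persist. The final scheme is sound, and $G$ is a minor of one of its fillings.

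To bound the width, fix a layer. For $x\in V(T)\setminus F$, define a bounded set $V_x$ of vertices of the scheme. For a cell it consists of the copies of its nodes. For a node it consists of the node and its vortex bag, if any. For a face it is empty.

Apart from the apices and the copies in cells of $F$, each vertex of the bag belongs to $V_x$ for a connected set of vertices $x$ of $T-F$. A branch assigned to $x\notin F$ has its attachments in $V_x\cup A$. A port on a leg with outer end $x$ is attached to a vertex of $V_x$.

In a tree decomposition of $T/F$, replace each $x\notin F$ by $V_x$ and each component of $T[F]$ by its sheet. Add a leaf bag for every cell in $F$, containing its copies and its sheet, and add $A$ to all bags. The attachments of each branch now lie in one bag. These decompositions can therefore be glued over all layers, which bounds the treewidth of the incidence graph.

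Now let $K$ be a component of $T[F]$. Its sheet has Euler genus at most $a$. Its large holes lie on $\partial R(K)$, so there are at most $m'+a$ of them. Each other hole belongs to a cell, and outside the sheet the set $A$ separates that cell from everything else.

If $S$ is given by Lemma 2.4(3) for an interval of legs, then $A\cup\bigcup_{x\in S}V_x$ separates the ports of this interval from all other ports. An initial segment of the ports consists of boundedly many such intervals, some entire holes of cells, and at most two further ports. So the depth is bounded. ∎

## 3 Schemes and terms

We next encode schemes by terms in a way that respects minors. This section does not depend on $\mathcal C$, and "bounded" refers to the width $w$.

### 3.1 Linked terms

Fix an integer $\ell$. For $0\le\theta\le\ell$ there is a *round sort* $(\theta)$ of *weight* $\theta$, and a *square sort* $[\theta]$ of weight $\ell+1$.

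A *symbol* consists of a graph on a subset of $\{1,\dots,\ell\}$, a tuple of distinct vertices called its *boundary*, and at most $\ell$ further such tuples called its *arguments*. Each tuple of length $\theta$ has sort $(\theta)$ or $[\theta]$. The sort of the symbol is the sort of its boundary. There are four kinds of symbols.

- A *gluing symbol* has only round sorts.
- A *sheet symbol* has round sort and a single argument, which is square. It specifies a closed surface of Euler genus at most $\ell$.
- A *letter* has square sort and exactly one square argument. It has a distinguished vertex and may carry a *flag*.
- An *end symbol* has square sort and no arguments.

A *term* is a tree of symbols with matching sorts, and its vertices are its *positions*. A *context* is a term with one leaf left blank. The *size* of either is its number of symbols.

Below a sheet symbol, the square arguments lead through a *word* of letters to an end symbol. If the first letter is flagged, the word describes a sheet in standard form. There is one port for each letter, attached to its distinguished vertex, and each flag starts a new hole.

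A term is *well-formed* if it has sort $(0)$, every word starts with a flagged letter, and every sheet has at most $\ell$ large holes. Its *value* is the scheme obtained by identifying each argument with the boundary of the symbol below it and adding the sheets. The width of the value is bounded in terms of $\ell$. A filling of a term means a filling of its value.

A *skip* is a pair $(u,u')$ of positions of the same sort such that $u'$ is strictly below $u$ and no position between them has smaller weight. Its *part* is the context consisting of the subterm at $u$ without the subterm at $u'$. The skip is *elementary* if no position between $u$ and $u'$ has their sort. A *jump* is a pair of ports of one sheet, used as an edge between their vertices.

A well-formed term is *linked* if the following holds for every elementary skip $(u,u')$. Its part contains disjoint paths of edges and jumps that join the $i$-th boundary vertex of $u$ to the $i$-th boundary vertex of $u'$, for all $i$. In each sheet these paths use at most $\ell$ jumps, no two of which cross in the order of the ports.

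**Lemma 3.1.** *For every $w$ there is $\ell$ such that every scheme of width at most $w$ is the value of a linked term.*

Before proving this, we explain its use. For terms or contexts, write $\mathbf s\sqsubseteq\mathbf t$ if $\mathbf s$ arises from $\mathbf t$ by cutting out pairwise disjoint parts of skips. This relation is transitive and is preserved by substitution. On each sort it is a well-quasi-order, by Friedman's theorem.

**Proposition 3.2** (Friedman, see [16]). *Finite rooted trees with labels from a fixed finite set of integers are well-quasi-ordered by the existence of an injection $f$ that preserves labels and lowest common ancestors, and such that, whenever $y$ is a child of $x$, no vertex strictly between $f(x)$ and $f(y)$ has a smaller label than $y$.*

To apply it, label each position by its weight. Give it one child that codes its symbol, and give that child one child coding the number of each argument. Add a root with a code of its own. Choose the codes distinct and larger than all weights. An injection as above can then stretch only the edges that enter positions, and it stretches them over skips.

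**Lemma 3.3.** *Let $\mathbf s\sqsubseteq\mathbf t$, where $\mathbf s$ is well-formed and $\mathbf t$ is linked. Then every filling of $\mathbf s$ is a minor of a filling of $\mathbf t$.*

*Proof.* Every skip is a concatenation of elementary ones. So each removed part has disjoint paths that match its two boundaries in order. Draw their jumps as disjoint arcs above the rows of holes. Contracting these paths makes the identifications required by $\mathbf s$.

Consider a sheet of $\mathbf s$. By the choice of weights, its word is a subword of the word of one sheet of $\mathbf t$, with the same closed surface. No jump passes over a surviving port. The surviving flags divide the holes of the larger sheet into blocks of consecutive holes, and each jump stays within one block.

Enclose each block and its jumps in a disc, and extend the surviving ports upwards to the boundary of that disc. Outside the discs we have a copy of the sheet of $\mathbf s$, with possibly one extra hole that has no ports. We draw the given filling there. ∎

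### 3.2 Finding a linked term

Let $D$ have width at most $w$. Give each isolated vertex a dummy element, and write $E$ for the set of elements. For $X\subseteq E$, let $V(X)$ be the set of incident vertices, and put
$$\partial X=V(X)\cap V(E\setminus X),\qquad\lambda(X)=|\partial X|.$$
The *order* $\lambda$ is symmetric and submodular. A set $A$ is *well-linked* if every partition of $A$ into two sets has a part of order at least $\lambda(A)$. We use the following uncrossing.

> **(U)** Let disjoint sets $Z_1,Z_2$ cover a well-linked set $A$, and choose $i$ with $\lambda(A\cap Z_i)\ge\lambda(A)$. Then moving all of $A$ into $Z_i$ increases neither $\lambda(Z_1)$ nor $\lambda(Z_2)$.

This follows from submodularity, applied to $A$ and $Z_i$ and to $A$ and $E\setminus Z_{3-i}$.

Let $\Delta\in X\subseteq E$ be a sheet with $m$ ports. Let $P_{\le i}$ and $P_{>i}$ be the vertex sets of its first $i$ ports and of its other ports. For $Z\subseteq X-\Delta$, put
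$$S_i(Z)=\partial X\cup\Big(\big(V(Z)\cup P_{\le i}\big)\cap\big(V((X-\Delta)\setminus Z)\cup P_{>i}\big)\Big).$$

**Lemma 3.4.** *Suppose that $X-\Delta$ is partitioned into well-linked sets. There are unions $\emptyset=Z_0\subseteq\dots\subseteq Z_m=X-\Delta$ of these sets such that the sets $S_i=S_i(Z_i)$ have the following properties.*

1. *$|S_i|\le w+\lambda(X)$.*
2. *If $i<j$ and $|S_i|=|S_j|$, then there are $|S_i|$ disjoint paths from $S_i$ to $S_j$. They use only edges and jumps of $Z_j\setminus Z_i$ and jumps among the ports $i+1,\dots,j$ of $\Delta$.*

*Proof.* Let $Z_i$ minimize $|S_i(Z)|$. Then (1) follows from the bound on the depth.

Replace $\Delta$ and $E\setminus X$ by two elements, incident with $P_{\le i}\cup\partial X$ and with $P_{>i}\cup\partial X$. Subsets of $X-\Delta$ keep their order, and $|S_i(Z)|$ is the order of $Z$ together with the first new element. By (U), we may take $Z_i$ to be a union of the given sets. Submodularity gives
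$$|S_i(Z\cap Z')|+|S_{i+1}(Z\cup Z')|\le|S_i(Z)|+|S_{i+1}(Z')|,$$
so we may replace $Z_{i+1}$ by $Z_i\cup Z_{i+1}$. The sets $\emptyset$ and $X-\Delta$ are minimizers for $i=0$ and $i=m$.

If (2) fails, Menger's theorem gives a smaller set $S$ separating $S_i$ from $S_j$. Let $U$ be the set of vertices reachable from $S_i\setminus S$ while avoiding $S$. Add to $Z_i$ the elements of $Z_j\setminus Z_i$ incident with $U$, and call the result $Z$. If one of the ports $i+1,\dots,j$ is attached to $U$, then $S_j(Z)\subseteq S$. Otherwise $S_i(Z)\subseteq S$. Both contradict minimality. ∎

We call the sets $Z_i\setminus Z_{i-1}$ the *columns*.

*Proof of Lemma 3.1.* Put $k=2(w+1)(2w+1)$. Two sets *cross* if they are neither disjoint nor nested. We build a family $\mathcal L$ as follows. For $\theta=0,\dots,k$ in turn, add non-empty well-linked sets of order $\theta$ that cross no member, for as long as possible. Finally add the missing singletons. Then $E\in\mathcal L$, and
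$$\text{a non-empty well-linked $Z$ with $\lambda(Z)\le k$ is in $\mathcal L$ or crosses a member of order at most $\lambda(Z)$.}\tag{4}$$
The *children* of a member are the maximal members properly contained in it.

**Claim 1.** *Let $Y\subsetneq X$ be members of order $\theta$, with no member of smaller order between them. Then every set $Z$ with $Y\subseteq Z\subseteq X$ has order at least $\theta$.*

Suppose not, and choose $Z$ of minimum order. Such a set is well-linked, since otherwise we could split it and use (U) to move $Y$ into one part. Among these sets, let $Z$ cross as few members of order at most $\lambda(Z)$ as possible. By (4) it crosses one, and we take a maximal such member $A$. Then $A\subseteq X\setminus Y$. By (U), one of $Z\cup A$ and $Z\setminus A$ has order at most $\lambda(Z)$. It crosses fewer of these members, a contradiction. This proves Claim 1.

Fix a member $X$ that is not a singleton, and let $W$ be the union of the boundaries of its children.

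**Claim 2.** *A union $Z\ne X$ of children with $\lambda(Z)\le k$ consists of at most $2^k$ children.*

If $Z$ is not well-linked, it splits into two sets of smaller order. By (U) we may take these to be unions of children. Iterating, we split $Z$ into at most $2^k$ well-linked unions of children. By (4), each of them is a single child. This proves Claim 2.

By the depth bound, two sheets share at most $2w+1$ vertices. Hence two children share at most $k$ vertices. With Claim 2, it follows that at most $2^k+1$ children have the same boundary. So a union of children that is incident with boundedly many vertices of $W$ consists of boundedly many children, all of bounded order.

**Claim 3.** *There is a bounded $q\ge2$ such that, if $\lambda(Y)\le k/2$, then $V(Y)$ or $V(E\setminus Y)$ contains at most $q$ vertices of $W$.*

Since $\lambda(X)\le k$, one of $X\cap Y$ and $X\setminus Y$ has order at most $k$. Apply (U) to all children, turning these two sets into unions $X_1$ and $X_2$ of children. By Claim 2 and symmetry, we may assume that $X_1$ has order at most $k$ and consists of at most $2^k$ children, possibly none. Then $V(X_1)\cap W$ is bounded.

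Now let $v\in V(Y)\setminus\partial Y$ lie on the boundary of a child $A\subseteq X_2$. We have $\lambda(A\setminus Y)\ge\lambda(A)$ and $v\notin\partial(A\setminus Y)$. So $\partial(A\setminus Y)$ has a vertex outside $\partial A$. That vertex lies in $\partial Y$ and is incident only with elements of $A$. There are at most $k/2$ such children, and each has order at most $k$ because it is not a singleton. This proves Claim 3.

Call $Y$ *light* if $|V(Y)\cap W|\le q$.

**Claim 4.** *Either $|W|$ is bounded, or there is a sheet $\Delta$ such that $|V(Z)\cap W|\le(2\lambda(Z)+1)q$ for all $Z\subseteq E-\Delta$.*

Assume that $|W|$ is large. Take a set $S$ of at most $w+1$ vertices of $I(D)$ whose deletion leaves at most half of $W$ in each component. Suppose that every element $e\in S$ lies in a light set $Y_e$ of order at most $2w+1$. Replace each $e$ by $\partial Y_e$. This gives at most $k/2$ vertices of $D$ whose deletion still leaves at most half of $W$ in each component. Grouping the components contradicts Claim 3.

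So some element $\Delta$, necessarily a sheet, lies in no such light set. Apply Lemma 3.4 to $\Delta$ and $E$, with the partition into singletons. Each column has order at most $2w+1$ and its complement contains $\Delta$. Hence each column is light.

Given $Z$, mark for each vertex of $\partial Z$ one column incident with it. If the columns $i+1,\dots,j$ are unmarked, then $Z\cap(Z_j\setminus Z_i)$ has its boundary in $S_i\cup S_j$, so its order is at most $2w$. By induction on $j$ it is light. Indeed, adding one column gives at most $2q$ vertices of $W$, and Claim 3 applies because $|W|>3q$. Thus $Z$ is a union of at most $2\lambda(Z)+1$ light sets. This proves Claim 4.

We now build the term from the top. A single edge or dummy element is a gluing symbol without arguments. If $|W|$ is bounded, we encode $X$ by a gluing symbol whose arguments are its children.

Otherwise take $\Delta$ from Claim 4. Applying the claim to $Z=X$ shows that $\Delta\in X$. Applying it to $X$ minus the child containing $\Delta$ shows that this child is $\{\Delta\}$. Use Lemma 3.4 with the other children. The columns have bounded order, so by Claim 4 each consists of boundedly many children of bounded order.

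Encode $X$ by a sheet symbol, a word, and an end symbol. The $i$-th letter has boundary $S_{i-1}$, square argument $S_i$, and the children in the $i$-th column as its other arguments. A member $\{\Delta\}$ that occurs as an argument has bounded order, and is encoded in the same way with empty columns.

For every elementary skip there are disjoint paths that join all vertices of its two boundaries. For round sorts this follows from Claim 1 and Menger's theorem, and for square sorts from Lemma 3.4. Choose the paths as short as possible, so that each uses at most one jump in each sheet, and direct them downwards.

In each sheet, pair the tails of the jumps with their heads by a non-crossing matching. After discarding any cycles that arise, we again have disjoint paths between the two boundaries. They define a bijection. Each position is the lower end of at most one elementary skip. So we can order the boundaries from the top down so that all these bijections preserve the order. The term is then linked. ∎

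## 4 Small terms and small fillings

Choose $\ell$ by Theorem 2.1 and Lemma 3.1. Let $\mathfrak L$ be the set of linked terms whose value is sound.

### 4.1 Universal terms

For fixed $\mathbf s$, the set $\{\mathbf t:\mathbf s\sqsubseteq\mathbf t\}$ is recognized by a nondeterministic tree automaton with $O(|\mathbf s|)$ states. Since $\sqsubseteq$ is a well-quasi-order, every downward closed set is regular. Call a set *directed* if any two of its members lie below a third. A well-quasi-order is a finite union of directed downward closed sets. Hence
$$\text{every regular set of terms or contexts is a finite union of regular directed sets.}\tag{5}$$

**Lemma 4.1.** *The set $\mathfrak L$ is regular.*

*Proof.* Being linked is expressible in monadic second-order logic on the term. For a given skip, the jumps in all sheets can be coded by $2\ell$ sets of letters. So the linked terms form a regular set [5]. By Lemma 3.3, $\mathfrak L$ is the intersection of this set with a downward closed set. ∎

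**Lemma 4.2.** *Let $J$ be a non-empty regular directed set of terms. Given $n$, one can compute in time $n^{O(1)}$ a term of $J$ that lies above all terms of $J$ of size at most $n$.*

*Proof.* We first show that in a fixed regular directed set of terms or contexts, any $\mathbf s$ and $\mathbf t$ have a common upper bound of size $O(|\mathbf s|+|\mathbf t|+1)$. Take a smallest upper bound. Mark the positions that survive in $\mathbf s$ or in $\mathbf t$, and their lowest common ancestors.

Run a deterministic automaton for the set, with states that record sorts. If an unmarked context had the same state at both ends, we could cut it out. This would only shrink parts of skips, so the result would still be an upper bound. Hence every unmarked component has bounded size.

A smallest upper bound can be found in polynomial time, by dynamic programming on a product automaton. We call this operation a *join*.

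Now classify terms by the state they reach in an automaton for $J$, and contexts by the function they induce on states. By (5), split each of these finitely many *types* into regular directed sets. Let $J_1,\dots,J_p$ be all the sets obtained. For $n=1,2,4,\dots$ we construct $\mathbf u_n^i\in J_i$ such that every term or context of size at most $n$ lies below some $\mathbf u_n^i$ of the same type. The case $n=1$ is a finite choice.

A term of size at most $2n$ splits at a centroid into one symbol and pieces of size at most $n$. For a context, first split at a median position on the path to the blank, and then split the terms hanging at that position. In both cases there are boundedly many symbols and pieces.

Replace each piece by an object $\mathbf u_n^i$ of the same type above it. This preserves the type of the whole and moves it upwards. Only boundedly many objects can result. Let $\mathbf u_{2n}^i$ be the join of $\mathbf u_n^i$ and all those objects that belong to $J_i$.

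Each doubling of $n$ multiplies the sizes by a constant, so the sizes are polynomial. Finally, join in $J$ the terms $\mathbf u_n^i$ of accepting type. ∎

### 4.2 Short descriptions

A small graph might occur only in fillings of very large terms of a given regular set. We show that this does not happen.

**Lemma 4.3.** *Let $J\subseteq\mathfrak L$ be regular. If an $n$-vertex graph $H$ is a minor of a filling of a term of $J$, then it is a minor of a filling of a term of $J$ of size $n^{O(1)}$.*

*Proof.* The filling contains a subdivision $M$ of a graph $H'\ge H$ with $p=O(n^2)$ vertices and edges. Keep only $M$ in the sheets, and suppress its non-principal vertices there. Each drawn edge is now incident with a principal vertex or is an *arc* between two ports.

Choose $M$ so that as few ports as possible are *used*, that is, are ends of drawn edges. Then a used port at a non-principal vertex is the end of exactly one drawn edge. From such a port, follow $M$ away from that edge until it reaches a principal vertex or enters the same sheet again. Call this path, which may be trivial, an *excursion*.

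**Claim.** *In each sheet, only $O(p)$ holes have used ports.*

Disregard the large holes. Disregard also the $O(p)$ holes that have a used port at a principal vertex or an excursion ending at one. Let a remaining hole have a used port. If all its excursions return to it, it has exactly two used ports, joined by an excursion. A curve along the hole could replace this excursion, contradicting minimality. So the hole has an excursion to another hole.

Suppose that there are $3t(t-1)$ such holes, and fix one excursion for each. A digraph of out-degree at most one is 3-colourable. So we can choose $t(t-1)$ of the holes such that none of their excursions ends on a chosen hole.

Erase the drawing in the sheet. Pair the far ends of these excursions consecutively in the order of the ports, and join each pair by an arc above the row of holes. This gives $\binom t2$ disjoint paths that link the chosen holes in pairs.

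After cutting along the new arcs, the chosen holes are still distinct boundary circles of one connected surface. We may therefore join the ends of the paths by $t$ disjoint trees in any prescribed pattern. This produces a $K_t$ minor in a filling, contrary to soundness. The claim follows.

We next mark positions of the term. For each principal vertex, mark a position that contains it, or the symbol of the sheet in which it is drawn. For each edge at a principal vertex, mark its position or the letters of its ports. Close the marked set under lowest common ancestors.

A sheet is *relevant* if its sheet symbol, its end symbol, or one of its letters is marked. There are $O(p)$ relevant sheets. In each of them, mark also:

- the sheet symbol and the end symbol;
- every letter with a marked position in one of its round arguments;
- the first and last letter of each hole that has a used port;
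- finally, the other end of each arc that has a marked end.

This makes $O(p)$ marks in each relevant sheet. A *segment* is a maximal run of unmarked letters of a relevant sheet, together with the subterms in their round arguments. A segment with a used port is an interval of one hole.

Cap the holes that have no used ports. An arc is *trivial* if, together with an interval of a segment, it bounds a disc without principal vertices. Two arcs are *parallel* if they bound such a disc together with two intervals of segments.

The surface has bounded genus, and it has $O(p)$ holes, marks, and principal vertices. By Euler's formula, the non-trivial arcs with unmarked ends fall into $O(p)$ parallel classes. Mark the ends of the outermost arcs of each class. There are now $O(p^2)$ marks in total.

The components of unmarked positions form $O(p^2)$ *groups* of the following kinds:

- a term or context whose outer sorts are round;
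- a segment without used ports;
- one or two segments without flags, such that all arcs with an end in them have both ends in them and lie in a disc.

In the last case, the disc meets the remaining holes only in these one or two intervals, and it avoids the rest of the drawing.

Take the disjoint union of the components of a group. There, the edges and arcs of $M$ form internally disjoint paths between boundary vertices. The *type* of the group records:

- its kind and its sorts;
- the state, or the function on states, that each component induces in an automaton for $J$;
- which boundary vertices coincide, and which pairs of them are joined by these paths;
- the directions of its intervals around the disc, if it has one.

There are finitely many types. Replace every group, with its paths and arcs, by a smallest one of the same type. The new term belongs to $J$ and has size $O(p^2)$.

The new arcs fit in the old discs. Holes with used ports remain distinct, because their first letters are marked. Holes without used ports can be placed anywhere off the drawing. So a filling of the new term contains a subdivision of $H'$. ∎

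### 4.3 Universal fillings

We need a theorem of Matoušek, Sedgwick, Tancer, and Wagner.

**Proposition 4.4** ([10]). *Consider two systems of at most $N$ arcs each in a compact surface, with their ends on its boundary. Suppose that the arcs within each system are disjoint except at their ends. Then some homeomorphism fixing the boundary pointwise takes the second system to one that crosses the first $O(N^4)$ times. The constant does not depend on the surface.*

**Lemma 4.5.** *Given a well-formed term of size $N$ and an integer $n$, one can construct in time $(N+n)^{O(1)}$ a filling that contains, as a minor, every graph on at most $n$ vertices that is a minor of some filling.*

*Proof.* As at the start of the previous proof, such a minor needs only $O(N+n^2)$ vertices and edges in each sheet. Fix $O(N)$ disjoint arcs that avoid the ports and cut the sheet into a disc.

Given a drawing, temporarily replace its interior vertices by small holes and apply Proposition 4.4. We get a drawing of the same graph, with the same ports, that crosses the fixed arcs at most $Q=(N+n)^{O(1)}$ times. Fix $Q$ points on each arc, and slide the crossings to these points.

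After cutting, we have a plane graph of polynomial size with roots on the boundary of a disc. Such a graph is a rooted minor of every sufficiently large cylindrical grid of polynomial size, for any placement of the roots on the outer cycle in the same cyclic order. To see this, expand it to a subcubic graph and take an orthogonal grid drawing with the roots on the top side. Then lead the roots to their places, using one concentric cycle for each.

So we draw such a grid in the disc and join its outer cycle to all ports and fixed points. Gluing the disc back gives the required filling of the sheet. ∎

## 5 The lower bound

*Proof of Theorem 1.5.* Take pairwise non-isomorphic triangulated polygons $B_1,\dots,B_m$, all on the same number $b$ of vertices. Let $\mathcal C_m$ be the class of graphs each of whose blocks is a minor of some $B_i$. It is an ideal of outerplanar graphs.

For each word $x$ over $\{1,\dots,m\}$ we define a graph $G_x\in\mathcal C_m$. The empty word gives a single vertex. The graph $G_{ix}$ consists of $B_i$ and three copies of $G_x$, joined by one edge each to three distinct vertices of $B_i$. A word of length $d$ gives a graph on at most $b3^d$ vertices.

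For $U\in\mathcal C_m$, let $N_d(U)$ be the number of words $x$ of length $d$ with $G_x\le U$. We prove by induction on $d$ that $N_d(U)\le|V(U)|^2$. The case $d=0$ is clear.

Root every component of $U$. For a vertex $v$ of a block $B$, let $U_{B,v}$ be the union of the components of $U-V(B)$ adjacent to $v$. Among the vertices of $B$ other than the one nearest the root, let $v_B$ maximize $|V(U_{B,v})|$. Call $(B,v)$ *light* if $v$ is neither $v_B$ nor the vertex of $B$ nearest the root.

In a model of $G_{ix}$, the top copy of $B_i$ is a minor of some block $B$. Comparing numbers of vertices and edges shows that $B\cong B_i$. Each of the corresponding branch sets contains exactly one vertex of $B$. So the three copies of $G_x$ lie in graphs $U_{B,v}$ for three distinct vertices $v$, and one of these pairs is light. The block $B$ determines $i$. Therefore
$$N_d(U)\le\sum_{(B,v)\text{ light}}N_{d-1}(U_{B,v})\le\sum_{(B,v)\text{ light}}|V(U_{B,v})|\,|V(U_{B,v_B})|\le|V(U)|^2 .$$
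The last inequality holds because an ordered pair of vertices is counted at most once, at the block where their paths to the root merge.

If $U$ contains all graphs of $\mathcal C_m$ on at most $n$ vertices, take $d=\lfloor\log_3(n/b)\rfloor$. Then $|V(U)|\ge m^{d/2}$, which is $\Omega(n^c)$ when $m\ge9^c$. ∎

## 6 Putting everything together

*Proof of Theorem 1.1.* The set $\mathfrak L$ is regular by Lemma 4.1. Its values are sound and have bounded width. By Theorem 2.1 and Lemma 3.1, every graph of $\mathcal C$ is a minor of a filling of one of them. ∎

*Proof of Theorem 1.2.* For the class of all graphs, take the complete graphs. So let $\mathcal C$ be a proper ideal. By (5), $\mathfrak L$ is a finite union of regular directed sets. The minors of the fillings of each set form a minor-closed class, and these classes cover $\mathcal C$. An ideal is not a finite union of proper minor-closed subclasses. Hence one of the sets, say $J$, generates all of $\mathcal C$.

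By Lemma 4.3, every graph of $\mathcal C$ on at most $n$ vertices is a minor of a filling of a term of $J$ of polynomial size. Lemma 4.2 computes one term $\mathbf u\in J$ above all these terms. By Lemma 3.3, all these graphs are minors of fillings of $\mathbf u$. Lemma 4.5 gives a single filling $U'_n$ that contains them all. It belongs to $\mathcal C$ because $\mathbf u$ is sound.

It remains to make the sequence increasing. Put $n_0=1$ and $n_{j+1}=\max\{n_j+1,|V(U'_{n_j})|\}$, so that $U'_{n_j}\le U'_{n_{j+1}}$. Let $U_n=U'_{n_j}$ for the least $j$ with $n_j\ge n$. This $n_j$ is polynomial in $n$, so $U_n$ is constructed in polynomial time. ∎

## 7 Discussion

**Effectiveness.** The algorithm of Theorem 1.2 uses finitely many automata that depend on the class. We obtained them by well-quasi-ordering, and we do not claim that they can be computed from the excluded minors. It would be useful to make this step effective, and to decide from the excluded minors whether a class is an ideal.

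**The exponent.** Our bounds are not explicit. Theorem 1.5 shows that no exponent works for all ideals. We do not know whether a single exponent works for all the classes of $K_t$-minor-free graphs.

**Finiteness of universal obstructions.** Corollary 1.4 assumes that a finite universal obstruction exists. One would exist for every minor-monotone parameter if minor-closed classes were well-quasi-ordered by inclusion [11]. We do not settle that conjecture. Theorem 1.1 represents each class by a regular set of terms, but the signature depends on the class, and the conjecture requires comparing descriptions of unbounded width.

## References

1. P. Bastide, L. Esperet, C. Groenland, C. Hilaire, C. Rambaud, A. Wesolek. Faithful universal graphs for minor-closed classes. arXiv:2504.19582.
2. H. L. Bodlaender, F. V. Fomin, D. Lokshtanov, E. Penninkx, S. Saurabh, D. M. Thilikos. (Meta) kernelization. *J. ACM* 63 (2016).
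3. O. Bodini. On the minimum size of a contraction-universal tree. *WG 2002*.
4. M. Chudnovsky, J. Codsi, A. Divoux, P. Seymour, L. Yepremyan. Rough structure. I. Exclusion among series-parallel graphs. arXiv:2611.29161.
5. B. Courcelle, J. Engelfriet. *Graph Structure and Monadic Second-Order Logic*. Cambridge University Press, 2012.
6. R. Diestel, K. Kawarabayashi, T. Müller, P. Wollan. On the excluded minor structure theorem for graphs of large treewidth. *J. Combin. Theory Ser. B* 102 (2012). arXiv:0910.0946.
7. D. Eppstein. Diameter and treewidth in minor-closed graph families. *Algorithmica* 27 (2000).
8. C. Gavoille, C. Hilaire. Minor-universal graph for graphs on surfaces. arXiv:2305.06673.
9. T. Korhonen. Linear-time algorithms for $k$-edge-connected components, $k$-lean tree decompositions, and more. *STOC 2025*.
10. J. Matoušek, E. Sedgwick, M. Tancer, U. Wagner. Untangling two systems of noncrossing curves. *Israel J. Math.* 212 (2016).
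11. C. Paul, E. Protopapas, D. M. Thilikos. Graph parameters, universal obstructions, and WQO. arXiv:2304.03688.
12. C. Paul, E. Protopapas, D. M. Thilikos, S. Wiederrecht. The Local Structure Theorem for Graph Minors with finite index. arXiv:2507.02769.
13. N. Robertson, P. D. Seymour. Graph Minors. *J. Combin. Theory Ser. B*: IV, 48 (1990); XIII, 63 (1995); XVI, 89 (2003); XVII, 77 (1999); XIX, 90 (2004); XX, 92 (2004); XXII, 102 (2012).
14. N. Robertson, P. D. Seymour, R. Thomas. Structural descriptions of lower ideals of trees. *Contemp. Math.* 147 (1993).
15. N. Robertson, P. D. Seymour, R. Thomas. Quickly excluding a planar graph. *J. Combin. Theory Ser. B* 62 (1994).
16. S. G. Simpson. Nonprovability of certain combinatorial properties of finite trees. In *Harvey Friedman's Research on the Foundations of Mathematics*, North-Holland, 1985.
17. D. M. Thilikos, S. Wiederrecht. The Graph Minor Structure Theorem through bidimensionality. arXiv:2306.01724.
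18. D. M. Thilikos, S. Wiederrecht. Excluding surfaces as minors in graphs. arXiv:2601.19230.
19. R. Thomas. A Menger-like property of tree-width: the finite case. *J. Combin. Theory Ser. B* 48 (1990).
20. K. Wagner. Über eine Eigenschaft der ebenen Komplexe. *Math. Ann.* 114 (1937).
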